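\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\q}{\quad}
\newcommand{\sk}{\par\smallskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\skn}{\par\smallskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\bsn}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Xc}{{\mathcal X}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\Vt}{\widetilde{V}}
\newcommand{\Mt}{\widetilde{\M}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
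\newcommand{\Gr}{{\rm Gr}}
\newcommand{\MHM}{{\rm MHM}}
\newcommand{\MHW}{{\rm MHW}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\can}{{\rm can}}
\newcommand{\Var}{{\rm Var}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\simto}{\xrightarrow{\ \sim\ }}
\begin{document}
\title[Proper morphisms with a K\"ahler fiber]{Decomposition theorem for proper morphisms\\with a K\"ahler fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} For a polarizable Hodge module and an arbitrary proper morphism of complex spaces, we prove the decomposition theorem and the relative hard Lefschetz theorem around any fiber which is K\"ahler. The morphism need not be K\"ahler near this fiber, and the direct images need not be polarizable. We also prove the direct image theorem for any cohomology class which is K\"ahler on every fiber, and Koll\'ar's torsion-freeness around any fiber in the Fujiki class.
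\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bsn
The direct image theorem for polarizable Hodge modules was established by M.~Saito for projective morphisms \cite{mhp}. He conjectured it for proper morphisms from K\"ahler manifolds, and proved the case of constant coefficients \cite{toh}, \cite{rem}. General coefficients on K\"ahler manifolds were treated by Mochizuki \cite{Mo} in the framework of regular twistor modules, see also \cite{Vi}. These results need a relative K\"ahler form on the total space, and such a form may fail to exist even around a {\it projective} fiber. This happens for the Kuranishi family of a projective K3 surface, and for very simple degenerations of tori (Example~2.7a). We show here that only the fiber matters.
\sk
Let $Z$ be a compact complex space. We call $\ell\in H^2(Z,\R)$ {\it numerically K\"ahler} if, for every irreducible closed subspace $V\subset Z$ of positive dimension, we have $\int_V\ell^{\dim V}>0$, and there is a bimeromorphic morphism $V'\to V$ from a compact K\"ahler manifold such that the pullback of $\ell$ lies in the closure of the K\"ahler cone. Any class which is K\"ahler (for instance, ample) on each irreducible component of $Z$ has this property. Fibers $X_y:=f^{-1}(y)$ are always given the reduced structure.
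\msn
{\bf Theorem 1.} {\it Let $f:X\to Y$ be a proper morphism of complex spaces, and $\M=((M,F),K)$ be a polarizable Hodge module of weight $w$ on $X$. Assume that one fiber $X_y$ has a numerically K\"ahler class $\ell$, and extend $\ell$ to a cohomology class on a neighborhood of $X_y$. Then, over a neighborhood of $y$, we have the isomorphisms
$$\ell^k:{}^p\!R^{-k}f_*K\simto{}^p\!R^kf_*K\q(k>0),\leqno(1)$$
$$\RR f_*K\cong\bigoplus_{j,Z}\IC_Z(L_{j,Z})[-j].\leqno(2)$$
Here $Z$ runs over irreducible closed subspaces, and $L_{j,Z}$ is a local system on a smooth dense Zariski-open subset of $Z$.}
\ms
Thus the decomposition theorem holds locally on the base for {\it every} deformation of a projective variety, with any singularities and any number of parameters. For submersions and constant coefficients Theorem~1 is classical \cite{De1}. The closest earlier result with singular fibers is the case where $X$ is a manifold, the coefficients are constant, and $Y$ is a curve, see \cite{GN} and Saito's appendix to \cite{KL}. When all the fibers satisfy the hypothesis, we get more.
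\msn
{\bf Theorem 2.} {\it Let $f$ and $\M$ be as above, and assume that every fiber has a numerically K\"ahler class.
\skn
{\rm(i)} The filtered direct image $f_*(M,F)$ is strict, and $\Hc^jf_*\M$ is a Hodge module of weight $w+j$, not necessarily polarizable.
\skn
{\rm(ii)} If for each $y$ the image of $H^2(X,\R)\to H^2(X_y,\R)$ contains a numerically K\"ahler class, then $(2)$ holds globally on $Y$, and so does $(1)$ for some $\ell\in H^2(X,\R)$.
\skn
{\rm(iii)} If one class $\ell\in H^2(X,\R)$ is numerically K\"ahler on every fiber, then $(1)$ underlies an isomorphism $\Hc^{-k}f_*\M\simto\Hc^kf_*\M(k)$. Moreover, for any polarization $S$ of $\M$, the primitive part of $\Hc^{-k}f_*\M$ is polarized by $(-1)^{k(k-1)/2}f_*S\circ({\rm id}\otimes\ell^k)$.}
\ms
Part (iii) contains \cite[Thm.\,1]{rem} and its extension to general Hodge modules. It also covers singular $X$. The problem of defining relative K\"ahler forms there, pointed out in \cite[Rem.\,1.2]{rem}, does not arise, since we use only a topological class.
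\sk
A compact space is {\it of class $\Cc$} if its irreducible components are bimeromorphic to compact K\"ahler manifolds. Theorem~1 is false around such a fiber (Example~2.7b), but the following remains true.
\msn
{\bf Theorem 3.} {\it Let $f:X\to Y$ be a proper morphism with one fiber $X_y$ of class $\Cc$. Then the filtered direct image of any graded-polarizable mixed Hodge module on $X$ is strict near $y$. If $X$ is a connected manifold, the sheaves $R^if_*\omega_X$ are torsion-free on $f(X)$ near $y$.}
\ms
Torsion-freeness is due to Koll\'ar \cite{Ko} in the projective case, and to Takegoshi \cite{Ta} for K\"ahler morphisms. Over a disk, Theorem~3 is close to Steenbrink's local freeness theorem \cite{St}.
\sk
The induction in \cite{mhp} uses polarizations of the direct images at each step, and in our situation these do not exist. We therefore stay on $X$ as long as possible. We apply nearby and vanishing cycle functors along {\it all} the coordinates of $Y$, and show that the resulting mixed Hodge module on $X_y$ is polarized by a single nilpotent operator. The same functors detect isomorphisms of germs of perverse sheaves at $y$. This reduces everything to Hodge theory on the singular space $X_y$. A deformation to the normal cone reduces the latter to the known normal crossing case.
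\sk
Section~1 is devoted to the fiber. In Section~2 we pass to its neighborhood, prove the three theorems, and give examples.

\sect{1. Hodge theory on the fiber}
After fixing terminology and listing the results that we use, we prove the hard Lefschetz theorem and the Hodge--Riemann relations for numerically K\"ahler classes.
\msn
{\bf 1.1.~Lefschetz structures.} Complex spaces are reduced, separated, finite-dimensional, and have countable topology. Hodge modules have real coefficients, and we use right $\D$-modules. On singular spaces, Hodge modules and their proper direct images are defined through local embeddings as in \cite[\S2]{mhp}, \cite[\S2]{mhm}. We write $\MHM(X)$ for the abelian category of {\it graded-polarizable} mixed Hodge modules. We trivialize $\R(1)$ by $2\pi i$, and omit most Tate twists.
\sk
Let $G=\bigoplus_{a\in\Z^r}G^a$ be a finite direct sum of real Hodge structures, or of polarizable Hodge modules, where $G^a$ has weight $w\pm a_1\pm\dots\pm a_r$ for a fixed choice of signs. Let $Q$ be a $(-1)^w$-symmetric pairing on $G$ which pairs $G^a$ with $G^{-a}$. Let $l_1,\dots,l_r$ be commuting $Q$-skew operators, with $l_i$ of degree $2e_i$. We assume that $Q$ and the $l_i$ are compatible with the Hodge filtration, up to the Tate twists dictated by the weights. We say that $G$ is {\it polarized by} $(l_1,\dots,l_r)$ if each $l_i$ has the hard Lefschetz property for the $i$-th grading, and $Q\circ({\rm id}\otimes l_1^{a_1}\cdots l_r^{a_r})$ is a polarization of the primitive part
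$$G^{-a}\cap\bigcap_i\Ker l_i^{a_i+1}\q(a\in\Z_{\ges0}^r).$$
\msn
{\bf Lemma~1.1a.} {\it Let $G$ be a graded Hodge structure polarized by $(l_1,\dots,l_r)$.
\skn
{\rm(i)} If $r=2$ and the two signs agree, then $G$ with its total grading is polarized by $l_1+l_2$.
\skn
{\rm(ii)} If a graded Hodge substructure is stable by the $l_i$ and has the hard Lefschetz property for each of them, then $Q$ is non-degenerate on it.
\skn
{\rm(iii)} Let $d$ be a morphism of Hodge structures of degree $e_1+e_2$ which commutes with the $l_i$, is self-adjoint or skew, and satisfies $d^2=0$. Then $\Ker d/\Img d$ is polarized by $(l_1,\dots,l_r)$.}
\msn
{\it Proof.} The positivity on the primitive parts is equivalent to that of $Q(x,C{\bf w}x)$ on $G$, where $C$ is the Weil operator and ${\bf w}$ is the Weyl element of ${\rm SL}_2^r$, see \cite[\S4]{GN}. Since ${\bf w}$ is also the Weyl element of the diagonal subgroup, we get (i). In (ii) the primitive parts of the substructure are contained in those of $G$, so the assertion follows from the Lefschetz decomposition. For $r=2$, assertion (iii) is \cite[Prop.\,4.2.2]{mhp}, \cite[Thm.\,4.5]{GN}. In general we apply this case to the primitive parts for $l_3,\dots,l_r$.
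\sk
The next lemma is a rescaling argument of a familiar kind, compare the limit arguments in \cite{dCM}.
\msn
{\bf Lemma~1.1b.} {\it Let $(G,Q)$ be a $\Z$-graded Hodge structure with a pairing as above, and $A,B$ be skew morphisms of degree $2$. Let $L$ be a finite increasing filtration by graded Hodge substructures such that, for some $e\in\Z$,
$$Q(L_a,L_b)=0\ \ (a+b<0),\q AL_a\subset L_{a+e},\q BL_a\subset L_{a+e+2}.$$
If $\Gr^LG$ is polarized by $\Gr\,A+\Gr\,B$, then $G$ is polarized by $A+cB$ for $0<c\ll1$.}
\msn
{\it Proof.} Split $L$ by graded Hodge substructures, and let $\delta_c$ be multiplication by $c^{-a/2}$ on the $a$-th summand. For $c\to0$ we have
$$c^{e/2}\,\delta_c(A+cB)\delta_c^{-1}\to\Gr\,A+\Gr\,B,\q Q\circ(\delta_c^{-1}\otimes\delta_c^{-1})\to\Gr\,Q.$$
The hard Lefschetz property is an open condition. Where it holds, the primitive parts vary continuously, so that positivity is open too. The lemma follows.
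\sk
Two gradings will occur. The first is the cohomological degree. If $S$ is a pairing on $K$ and $f$ is proper, the induced pairing between ${}^p\!R^jf_*K$ and ${}^p\!R^{-j}f_*K$ will be multiplied by $\sigma(j):=(-1)^{j(j+1)/2}$, as in \cite[5.3.1]{mhp}. We have
$$\sigma(i+j)=(-1)^{ij}\sigma(i)\sigma(j).\leqno(1.1.1)$$
With this sign, classes of degree 2 act as skew operators. By the Leibniz rule, the differential $d_1$ attached to a self-dual filtration of $K$ is self-adjoint.
\sk
The second grading comes from the weight filtration. We call $(\Nc,N,S)$ a {\it nilpotent orbit of weight} $w$ on $X$ if the following conditions hold:
\skn
(a) $\Nc\in\MHM(X)$, and $N:\Nc\to\Nc(-1)$ is a morphism in $\MHM(X)$.
\skn
(b) $S$ is a $(-1)^w$-symmetric pairing given by an isomorphism $\Nc\cong({\mathbb D}\Nc)(-w)$ in $\MHM(X)$, and $N$ is skew for it.
\skn
(c) $\Gr^W\Nc$ is polarized by $N$, where $\Gr^W_{w+k}\Nc$ is placed in degree $-k$.
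\skn
A polarized Hodge module is a nilpotent orbit with $N=0$.
\msn
{\bf 1.2.~Results on Hodge modules.} We use the following known statements.
\msn
(A) {\it Structure theorem} (\cite[Thm.\,3.21]{mhm}, see also \cite[Thm.\,1.3]{ypg}). Polarizable Hodge modules with strict support $Z$ are equivalent to polarizable variations of Hodge structure with quasi-unipotent local monodromies on smooth dense Zariski-open subsets of $Z$. Polarizations correspond, up to a sign depending only on $\dim Z$. Polarizable Hodge modules of a given weight form a semisimple category.
\sk
A continuous family of non-degenerate hermitian forms on a connected space has constant signature. Hence, for a graded polarizable Hodge module as in 1.1, being polarized by $(l_1,\dots,l_r)$ can be tested at {\it one} general point of each strict support. So Lemma~1.1a\,(i), (iii) hold for Hodge modules, and so does Lemma~1.1b if there are finitely many strict supports.
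\msn
(B) {\it Projective direct images} (\cite[Thm.\,5.3.1]{mhp}, \cite[Thm.\,2.14]{mhm}, \cite{toh}). Let $\pi$ be projective with relatively ample class $\eta$. Filtered direct images of objects of $\MHM$ are strict, and the $\Hc^j\pi_*$ commute with nearby cycles. If $\M$ is polarized, then $\bigoplus_j\Hc^j\pi_*\M$ is polarized by $\eta$. Moreover $\pi_*\M\cong\bigoplus_j\Hc^j\pi_*\M[-j]$, compatibly for the filtered $\D$-modules and the $\R$-complexes, by the canonical decomposition of \cite{De2}.
\msn
(C) {\it Cycle functors} (\cite[\S5.2]{mhp}, \cite{dual}, \cite[2.6, 2.17]{mhm}). Let $h$ be a holomorphic function on $X$. Let $\Theta$ be $\psi_h$ (with all eigenvalues) or $\varphi_{h,1}$, shifted so as to preserve perverse sheaves, and put $w_{\Theta}:=w-1$ or $w$ respectively. The functor $\Theta$ is exact on $\MHM(X)$, carries a functorial morphism $N_h:\Theta\to\Theta(-1)$, and commutes with duality up to a Tate twist. So a pairing $S$ of mixed Hodge modules induces a pairing $\Theta S$, naturally in both arguments, for which $N_h$ is skew.
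\sk
Let $(\M,S)$ be polarized of weight $w$. Then $(\Theta\M,N_h,\Theta S)$ is a nilpotent orbit of weight $w_{\Theta}$, and the unipotent part $\psi_{h,1}\M$ is one of weight $w-1$. The morphisms
$$\can:\psi_{h,1}\M\to\varphi_{h,1}\M,\q\Var:\varphi_{h,1}\M\to\psi_{h,1}\M(-1)$$
are adjoint up to sign, and both compositions equal $N_h$. If no strict support of $\M$ lies in $h^{-1}(0)$, then $\can$ is surjective and $\Var$ is injective. On objects supported in $h^{-1}(0)$ we have $\psi_h=0$ and $\varphi_{h,1}={\rm id}$.
\sk
We may assume that $\Theta$ takes $(-1)^w$-symmetric pairings to $(-1)^{w_{\Theta}}$-symmetric ones in the mixed case as well. Indeed, we can replace $\Theta S$ with $\frac12\bigl(\Theta S+(-1)^{w-w_{\Theta}}\,{}^t(\Theta\,{}^tS)\bigr)$ without affecting the properties above.
\msn
(D) {\it Strictness criterion} (\cite[Prop.\,3.3.17 and \S3.4]{mhp}). Let $f:X\to Y$ be proper, $g$ be a function on $Y$, and $h:=g\circ f$. Let $\Nc\in\MHM(X)$, and assume that the filtered direct images of $\psi_h\Nc$ and $\varphi_{h,1}\Nc$ are strict. Then, near $g^{-1}(0)$, the filtered direct image of $\Nc$ is strict, the $\Hc^jf_*\Nc$ are quasi-unipotent and regular along $g$, and
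$$\psi_g\Hc^jf_*\Nc=\Hc^jf_*\psi_h\Nc,\q\varphi_{g,1}\Hc^jf_*\Nc=\Hc^jf_*\varphi_{h,1}\Nc\leqno(1.2.1)$$
as filtered modules with real structure. For the underlying perverse sheaves, (1.2.1) requires only the properness of $f$.
\msn
(E) {\it Weight spectral sequence} (\cite[5.1.14]{mhp}, \cite[Prop.\,2.15]{mhm}). The $W$-filtered objects whose $\Gr^W_k$ are (not necessarily polarizable) Hodge modules of weight $k$ form an abelian category $\MHW(Y)$, whose morphisms are strict for $F$ and $W$. Let $f$ be proper and $\Nc\in\MHM(X)$. Assume that the filtered direct images of the $\Gr^W_k\Nc$ are strict, and that $\Hc^jf_*\Gr^W_k\Nc$ is a Hodge module of weight $j+k$. Then the filtered direct image of $\Nc$ is strict, $\Hc^jf_*\Nc\in\MHW(Y)$, and the weight spectral sequence degenerates at $E_2$.
\msn
(F) {\it Normal crossing case.} Let $Z$ be a compact K\"ahler manifold. Let $\M$ be a polarized Hodge module of weight $w$ with strict support $Z$ which is a variation of Hodge structure outside a divisor with simple normal crossings. Then its filtered direct image to a point is strict, $H^j(Z,\M)$ is a Hodge structure of weight $w+j$, and $H^{\bullet}(Z,\M)$ is polarized by any K\"ahler class. The $L^2$ theory is in \cite{CKS}, \cite{KK1}. The comparison of the Hodge filtrations was announced in \cite{KK2}, and is proved in \cite{Mo} (see \S1.2 there).
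\msn
{\bf 1.3.~Spaces of class $\Cc$.} The class $\Cc$ is stable under taking closed subspaces, and a space projective over a space of class $\Cc$ is of class $\Cc$, see \cite{Fk}, \cite{Va}. By Hironaka's Chow lemma \cite{Hi}, an irreducible space of class $\Cc$ is the target of a {\it projective} bimeromorphic morphism from a compact K\"ahler manifold, which can be taken to dominate any given modification.
\sk
We say that $\alpha\in H^2(Z,\R)$ has {\it type} $(1,1)$ if its pullback to every compact K\"ahler manifold mapping to $Z$ has type $(1,1)$. First Chern classes have this property. So do numerically K\"ahler classes, since after a modification a map with image $V$ factors through the manifold $V'$ of the definition.
\msn
{\bf Proposition~1.3.} {\it Let $Z$ be of class $\Cc$. For $\Nc\in\MHM(Z)$ the filtered direct image to a point is strict, and the weight spectral sequence degenerates at $E_2$. The $H^j(Z,\Nc)$ form a cohomological functor with values in mixed Hodge structures. If $\M$ is polarized of weight $w$, then $H^j(Z,\M)$ is pure of weight $w+j$, and the induced pairing and the action of classes of type $(1,1)$ are compatible with the Hodge structures.}
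\msn
{\it Proof.} Let $(\M,S)$ be polarized with strict support $V$. Take a projective bimeromorphic morphism $\pi:\Vt\to V$ from a compact K\"ahler manifold such that the generic variation of $\M$ is defined outside a divisor with simple normal crossings on $\Vt$. Let $(\Mt,\widetilde S)$ be its extension to $\Vt$ given by (A). By (B), $\M$ is a direct factor of $\pi_*\Mt$. The restriction of $\pi_*\widetilde S$ to this factor is $S$, since the two agree generically. The inclusion of the factor commutes with the action of $H^2(V,\R)$. So the pure case follows from (F), and the mixed case from (E). The connecting morphisms respect $W$ because short exact sequences in $\MHM(Z)$ split after taking $\Gr^W_k$.
\msn
{\bf Lemma~1.3.} {\it Let $\pi:E\to B$ be a projective morphism of spaces of class $\Cc$ with relatively ample class $\eta$. Let $\ell\in H^2(B,\R)$ be a class of type $(1,1)$ which polarizes the cohomology of every polarized Hodge module on $B$. Then, for any polarized Hodge module $\M$ on $E$, the cohomology $H^{\bullet}(E,\M)$ is polarized by $\pi^*\ell+c\eta$ for $0<c\ll1$.}
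\msn
{\it Proof.} Let $L$ be the filtration induced by the perverse truncations of $\RR\pi_*K$. By (B) it is a filtration by Hodge substructures, and
$$\Gr^L_aH^{i+a}(E,\M)=H^i(B,\Hc^a\pi_*\M).$$
It satisfies the three conditions of Lemma~1.1b for $A=\pi^*\ell$, $B=\eta$, $e=0$. Apply the hypothesis to the $\eta$-primitive parts of the $\Hc^a\pi_*\M$, which are polarized by (B). This shows that $\Gr^LH^{\bullet}(E,\M)$, graded by $(i,a)$, is polarized by $(\ell,\eta)$. Here (1.1.1) accounts for the Koszul sign $(-1)^{ia}$. We conclude by Lemmas~1.1a\,(i) and 1.1b.
\msn
{\bf 1.4.~Cohomology of nilpotent orbits.} The following is the argument of \cite[5.3.4]{mhp} over a point.
\msn
{\bf Proposition~1.4.} {\it Let $(\Nc,N,S)$ be a nilpotent orbit of weight $w$ on a space $Z$ of class $\Cc$. Assume that $\ell\in H^2(Z,\R)$ polarizes the cohomology of each $N$-primitive part of $\Gr^W\Nc$. Then
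$$\bigoplus_{k,j}\Gr^W_{w+j+k}H^j(Z,\Nc),$$
graded by $(-k,j)$, is polarized by $(N,\ell)$.}
\msn
{\it Proof.} By the Lefschetz decomposition of $\Gr^W\Nc$, the $E_1$-term $\bigoplus_{k,j}H^j(Z,\Gr^W_{w+k}\Nc)$ of the weight spectral sequence is polarized by $(N,\ell)$. The differential $d_1$ has degree $(1,1)$, commutes with $N$ and $\ell$, and is self-adjoint. Lemma~1.1a\,(iii) and the $E_2$-degeneration give the assertion.
\sk
Note that $\ell$ need not respect the Hodge filtration of $H^{\bullet}(Z,\Nc)$ before passing to $\Gr^W$.
\msn
{\bf 1.5.~Deformation to the normal cone.} We can now prove the main result of this section.
\msn
{\bf Theorem~1.5.} {\it Let $\ell$ be a numerically K\"ahler class on a compact complex space $Z$. For every polarized Hodge module $(\M,S)$ on $Z$, the cohomology $H^{\bullet}(Z,\M)$ is polarized by $\ell$.}
\msn
{\it Proof.} We use induction on $\dim Z$, the case of dimension 0 being trivial. The pullback of $\ell$ by a finite morphism is numerically K\"ahler. Indeed, if $V_1\to V$ is finite and surjective with $V_1$ irreducible, then a projective desingularization of the main component of $V_1\times_VV'$ is projective over $V'$. It is therefore K\"ahler, and the pullback of $\ell$ to it is nef of positive volume. So we may assume that $Z$ is irreducible and normal, and that $\M$ has strict support $Z$. Let $w$ be the weight of $\M$.
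\sk
We first choose a suitable blow-up. On a K\"ahler desingularization of $Z$, the pullback of $\ell$ contains a K\"ahler current by \cite[Thm.\,2.12]{DP}. Regularizing this current and resolving its singularities as in the proof of \cite[Thm.\,3.4]{DP}, we get a projective desingularization $\pi:\Zt\to Z$ with
$$\pi^*\ell=\omega+[D],\leqno(1.5.1)$$
where $\omega$ is a K\"ahler class and $D$ is an effective $\Q$-divisor. Such an expression persists under blow-ups along smooth centers. We may thus assume that the generic variation of $\M$ is defined outside a divisor with simple normal crossings on $\Zt$.
\sk
By (1.5.1) and the Nakai--Moishezon criterion, $-D$ is ample on the fibers of $\pi$, hence $\pi$-ample. For $m$ sufficiently divisible, $\pi$ is then the blow-up of the ideal $\I:=\pi_*\OO_{\Zt}(-mD)\subset\OO_Z$, with $\OO_{\Zt}(1)=\OO_{\Zt}(-mD)$. The zero set $B$ of $\I$ has smaller dimension than $Z$.
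\sk
Let $t$ be the coordinate of $\C$, and $b:\Xc\to Z\times\C$ be the blow-up of the ideal $(\I,t)$. It is an isomorphism over $t\ne0$. The fiber over $t=0$ is
$$\Xc_0=\Zt\cup E\q\text{with}\q E:=b^{-1}(B\times\{0\}).$$
Put $\eta:=c_1(\OO_{\Xc}(1))$ and $\ell_c:=b^*\ell+c\eta$. By (1.5.1), the restriction of $\ell_c$ to $\Zt$ is $(1-cm)\pi^*\ell+cm\omega$. This is a K\"ahler class for $0<c<1/m$.
\sk
By (A), the pullback of the generic variation of $\M$ defines Hodge modules $\M'$, $\M''$ of weight $w+1$ with strict supports $Z\times\C$, $\Xc$ respectively. We have $\psi_t\M'=\M$ with trivial monodromy, and we choose the polarization of the variation so that it induces $S$. Consider the nilpotent orbit $\Nc:=\psi_t\M''$ of weight $w$ on $\Xc_0$. It coincides with $\M$ on $\Xc_0\setminus E=Z\setminus B$. Hence each primitive part of $\Gr^W\Nc$ is the orthogonal sum of a module with strict support $\Zt$ and a module supported in $E$. To the first we apply (F). To the second we apply Lemma~1.3 for $E\to B$, using the inductive hypothesis on $B$. Proposition~1.4 then shows that
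$$\Gr^WH^{\bullet}(\Xc_0,\Nc)\ \text{ is polarized by }(N,\ell_c)\q(0<c\ll1).\leqno(1.5.2)$$
\sk
On the other hand, $\psi_t$ depends only on the restriction to $t\ne0$. By (B) we thus have $b_*\Nc=\psi_t\M'=\M$, and
$$H^{\bullet}(\Xc_0,\Nc)=H^{\bullet}(Z,\M),$$
compatibly with the Hodge filtrations, the real structures, and the pairings. The operator $N$ vanishes on this space. So does $\eta$, since $\OO_{\Xc}(1)$ is trivial on $t\ne0$. Now (1.5.2) implies that $W$ is trivial on each $H^j$, and that $H^{\bullet}(Z,\M)$ is polarized by $\ell_c=\ell$. This proves Theorem~1.5.
\msn
{\bf Remark~1.5.} For a K\"ahler class on an ambient manifold, see \cite{Mo}. For K\"ahler classes on singular spaces, Shentu and Zhao \cite{SZ} obtained the hard Lefschetz theorem and a Hodge structure by $L^2$ methods. They left as a conjecture the comparison of this structure with the Hodge filtration of \cite{mhp}, which is the one needed below.

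\sect{2. From the fiber to its neighborhood}
We now transport Theorem~1.5 to the base by iterating the cycle functors. In 2.1--2.5 the space $Y$ may be shrunk around $y$ at any time. Using a local embedding, we assume there that $Y$ is a manifold with coordinates $t_1,\dots,t_m$ centered at $y$. Functions on $Y$ and their pullbacks to $X$ are denoted by the same letters.
\msn
{\bf 2.1.~Stability of nilpotent orbits.} Let $g$ be a function on $Y$, and $\Theta$ be $\psi_g$ or $\varphi_{g,1}$.
\msn
{\bf Proposition~2.1.} {\it If $(\Nc,N,S)$ is a nilpotent orbit of weight $w$ on $X$, then the triple $(\Theta\Nc,\Theta N+cN_g,\Theta S)$ is a nilpotent orbit of weight $w_{\Theta}$ near $X_y$ for $0<c\ll1$.}
\msn
{\it Proof.} Conditions (a) and (b) hold by (C). To check (c), put $G:=\Gr^W\Theta\Nc$, and let $L$ be the filtration of $G$ induced by the submodules $\Theta W_{w+a}\Nc$. By exactness,
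$$\Gr^L_aG=\bigoplus_i\Gr^W_{w_{\Theta}+a+i}\,\Theta\,\Gr^W_{w+a}\Nc.$$
We place the $i$-th summand in degree $(-a,-i)$. Apply (C) to the $N$-primitive parts of $\Gr^W\Nc$, polarized by $S\circ({\rm id}\otimes N^a)$. By the Lefschetz decomposition and the naturality of $\Theta S$, we see that $\Gr^LG$ is polarized by $(\Theta N,N_g)$. Hence it is polarized by their sum.
\sk
The filtration $L$ is self-dual, is lowered by 2 under $\Theta N$, and is preserved by $N_g$. Since $X_y$ is compact, only finitely many strict supports of $G$ meet a small neighborhood of it. So Lemma~1.1b applies with $e=-2$, and gives (c).
\msn
{\bf 2.2.~Iterated cycle functors.} We consider the $2^m$ exact functors
$$\Phi=\Theta_m\circ\dots\circ\Theta_1\q\text{with}\q\Theta_i\in\{\psi_{t_i},\,\varphi_{t_i,1}\},$$
both on $X$ and on $Y$. Their values are supported on $X_y$ and on $\{y\}$ respectively. Let $p$ be the number of indices with $\Theta_i=\psi_{t_i}$.
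\msn
{\bf Lemma~2.2.} {\it A perverse sheaf $P$ on $Y$ vanishes near $y$ if $\Phi P=0$ for every $\Phi$. Consequently a morphism of perverse sheaves is zero, or bijective, near $y$ if it becomes so under every $\Phi$.}
\msn
{\it Proof.} It suffices to show that $y\in\Supp P$ and $g(y)=0$ imply $y\in\Supp(\psi_gP\oplus\varphi_{g,1}P)$. By exactness we may replace $P$ with a nonzero subquotient $\IC_Z(L)$ such that $y\in Z$. If $g$ vanishes on $Z$, then $\varphi_{g,1}P=P$. Otherwise $Z\cap g^{-1}(0)$ has pure codimension 1 in $Z$. At its general points the Milnor fiber of $g|_Z$ is a nonempty disjoint union of contractible sets, all contained in the domain of $L$. So the support of $\psi_gP$ is the whole of $Z\cap g^{-1}(0)$, which contains $y$.
\sk
Until the end of 2.4 we assume that $X_y$ has a numerically K\"ahler class $\ell$. For $\Nc\in\MHM(X)$ put
$$T^j\Nc:=H^j(X_y,\Phi\Nc).$$
By Proposition~1.3 this is a cohomological functor with values in mixed Hodge structures. If $K$ is the underlying perverse sheaf of $\Nc$, then (1.2.1) gives an identification of real vector spaces
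$$T^j\Nc=\Phi\,{}^p\!R^jf_*K,\leqno(2.2.1)$$
which is compatible with $\ell$ and with the connecting morphisms. The functors $\Phi$ and $T^j$ carry the functorial operator
$$\nu:=c_1N_{t_1}+\dots+c_mN_{t_m}\q(1\gg c_1\gg\dots\gg c_m>0).$$
\msn
{\bf Proposition~2.2.} {\it For a nilpotent orbit $(\Nc,N,S)$ of weight $w$ on $X$, the bigraded Hodge structure
$$\bigoplus_{k,j}\Gr^W_{w-p+j+k}T^j\Nc$$
is polarized by $(N+\nu,\ell)$. The $c_i$ can be chosen to work for any given finite set of nilpotent orbits.}
\msn
{\it Proof.} Choose $c_1,\dots,c_m$ successively by Proposition~2.1. Then $(\Phi\Nc,N+\nu,\Phi S)$ is a nilpotent orbit of weight $w-p$ on $X_y$. By Theorem~1.5 it satisfies the hypothesis of Proposition~1.4.
\sk
Each argument below involves finitely many nilpotent orbits, and the $c_i$ are chosen accordingly.
\msn
{\bf 2.3.~Weights.} Consider the abelian category of pairs $(H,\nu)$, where $H$ is a mixed Hodge structure and $\nu:H\to H(-1)$ is a morphism. We say that $(H,\nu)$ has {\it center} $a$ if the maps
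$$\nu^k:\Gr^W_{a+k}H\to\Gr^W_{a-k}H\q(k\ges0)\leqno(2.3.1)$$
are bijective. Since $\Gr^W$ is exact, the kernel and cokernel of a morphism between objects of center $a$ have center $a$.
\sk
A morphism $u$ from an object of center $a$ to an object of center $a'<a$ vanishes. Indeed, let $x\in\Gr^W_{a+k}H$ be primitive, so that $\nu^{k+1}u(x)=0$. The map $\nu^{k+a-a'}$ is injective on $\Gr^W_{a+k}$ of the target, so $u(x)=0$.
\sk
If $\M$ is polarizable of weight $w$, then $(T^j\M,\nu)$ has center $w-p+j$ by Proposition~2.2. These facts replace the usual theory of weights on $Y$.
\msn
{\bf Lemma~2.3a.} {\it For $\Nc\in\MHM(X)$, the spectral sequence $T^j\Gr^W_i\Nc\Rightarrow T^j\Nc$ degenerates at $E_2$. If $\Nc$ has weights $\ges w$, then $(2.3.1)$ is surjective for $H=T^j\Nc$ and $a=w-p+j$.}
\msn
{\it Proof.} The term $T^j\Gr^W_i\Nc$ has center $i-p+j$. The differential $d_1$ preserves the center, so the $E_2$-terms have the same centers. For $r\ges2$ the differential $d_r$ lowers the center, hence vanishes. Under the last hypothesis, $T^j\Nc$ is therefore a successive extension of objects with centers $\ges a$. For each of them (2.3.1) is surjective, and this property is stable under extensions.
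\msn
{\bf Lemma~2.3b.} {\it Let $(\Nc,N,S)$ be a nilpotent orbit of weight $w$ with underlying perverse sheaf $K$. Let $E^j_k$ be the cohomology of the differential $d_1$ of the weight spectral sequence at the term ${}^p\!R^jf_*\Gr^W_{w+k}K$. Then $N^k:E^j_k\to E^j_{-k}$ is bijective near $y$ for $k\ges0$.}
\msn
{\it Proof.} Apply Proposition~2.2 to the $N$-primitive parts of $\Gr^W\Nc$. It shows that
$$G:=\bigoplus_{k,j,i}\Gr^W_{w+k-p+j+i}\,T^j\Gr^W_{w+k}\Nc,$$
graded by $(-k,j,-i)$, is polarized by $(N,\ell,\nu)$. The differential $d_1$ of the self-dual filtration $\Phi W_{\bullet}\Nc$ is a morphism of mixed Hodge structures. It induces a self-adjoint differential of degree $(1,1,0)$ on $G$, which commutes with the three operators. By Lemma~1.1a\,(iii), $N$ has the hard Lefschetz property on its cohomology. This cohomology is $\bigoplus\Gr^W\Phi E^j_k$ by (2.2.1), and we conclude by Lemma~2.2.
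\msn
{\bf 2.4.~Proof of Theorem~1.} Fix a polarization of $\M$, and put $P^j:={}^p\!R^jf_*K$. By Proposition~2.2, the map $\ell^k:T^{-k}\M\to T^k\M$ is bijective on $\Gr^W$, hence bijective. So (1) follows from (2.2.1) and Lemma~2.2. Deligne's criterion \cite{De1}, \cite{De2} then gives $\RR f_*K\cong\bigoplus_jP^j[-j]$ near $y$.
\sk
We next show that, for every germ of function $g$ vanishing at $y$,
$$\varphi_{g,1}P^j=\Img\can\oplus\Ker\Var\q\text{near}\ y.\leqno(2.4.1)$$
This is clear for the direct factors of $\M$ supported in $g^{-1}(0)$, so assume that there are none. By (C) we have an exact sequence in $\MHM(X)$
$$0\to\varphi_{g,1}\M\xrightarrow{\ \Var\ }\psi_{g,1}\M(-1)\to\Nc\to0,\leqno(2.4.2)$$
where $\Nc$ is the cokernel of $N_g$. Thus $\Nc$ has weights $\ges w+1$, and $N_g$ acts by zero on it. Fix $\Phi$, and put
$$A^j:=T^j\psi_{g,1}\M,\q B^j:=T^j\varphi_{g,1}\M,\q R^j:=\Ker(\Var:B^j\to A^j).$$
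By Proposition~2.2, both $\Gr^WA^{\bullet}$ and $\Gr^WB^{\bullet}$ are polarized by $(N_g+\nu,\ell)$. For $a:=w-p+j$, consider the maps
$$(N_g+\nu)^k:\Gr^W_{a+k}R^j\to\Gr^W_{a-k}R^j\q(k\ges0).\leqno(2.4.3)$$
They are injective, since $R^j\subset B^j$. By the long exact sequence of (2.4.2), $R^j$ is a quotient of $T^{j-1}\Nc$, compatibly with $N_g$ and $\nu$. Since $N_g=0$ on $\Nc$, Lemma~2.3a shows that the maps (2.4.3) are also surjective.
\sk
The hard Lefschetz property for $\ell$ holds on $\Gr^WR^{\bullet}$ too, because it holds on the source and target of $\Gr^W\Var$. By Lemma~1.1a\,(ii) the pairing is non-degenerate on $\Gr^WR^{\bullet}$, and therefore on $R^{\bullet}$. Now $\can$ and $\Var$ are adjoint for the non-degenerate pairings on $A^{\bullet}$ and $B^{\bullet}$, so that $\Img\can$ is the orthogonal complement of $R^{\bullet}$. We get $B^j=\Img\can\oplus R^j$ for every $\Phi$, and (2.4.1) follows from Lemma~2.2.
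\sk
Finally, (2.4.1) means that $P^j=P'\oplus P''$ near $y$, where $P''$ is supported in $g^{-1}(0)$ and $P'$ has no nonzero subobject or quotient supported there, see \cite[Lem.\,5.1.4]{mhp}. Let $d$ be the dimension of the germ of $\Supp P^j$ at $y$. There is nothing to prove if $d=0$. If $d>0$, choose $g$ not vanishing identically on any $d$-dimensional component, and such that outside $g^{-1}(0)$ the perverse sheaf $P^j$ is a shifted local system on a $d$-dimensional manifold. Then $P'$ is a direct sum of intersection complexes. The factor $P''$ has support of smaller dimension, and inherits (2.4.1) for all germs of functions. By induction on $d$ we obtain (2). Theorem~1 is proved.
\msn
{\bf Remark~2.4a.} As usual, (2) implies the local invariant cycle theorem, see \cite[6.2.9]{BBD}. Lemmas~2.2 and 2.3a show in addition that the weight spectral sequence for the perverse direct images of any $\Nc\in\MHM(X)$ degenerates at $E_2$ near $y$.
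\msn
{\bf Remark~2.4b.} The isomorphism (2) is one of constructible complexes. We do not claim that the {\it filtered} complex $f_*(M,F)$ splits, since $\ell$ need not have type $(1,1)$ on the neighboring fibers. Nor do we claim that one K\"ahler fiber suffices for the $\Hc^jf_*\M$ to be Hodge modules at the neighboring points.
\msn
{\bf 2.5.~Proof of Theorem~3.} We prove strictness near $y$ for all $\Nc\in\MHM(X)$ supported in $\{t_1=\dots=t_k=0\}$, by decreasing induction on $k$. For $k=m$ this is Proposition~1.3. For $k<m$, the inductive hypothesis applies to $\psi_{t_{k+1}}\Nc$ and $\varphi_{t_{k+1},1}\Nc$, and (D) gives the assertion for $\Nc$. The case $k=0$ is the first statement of the theorem. It follows that the conclusions of (D) hold near $y$ for every $\Nc$ and every $g$.
\sk
Torsion-freeness is now deduced as in \cite{kcon}. Let $X$ be a connected manifold of dimension $n$, and $\M$ be the constant Hodge module, so that $M=F_{-n}M=\omega_X$ and $F_{-n-1}M=0$. By strictness,
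$$F_{-n}\Hc^if_*M=R^if_*\omega_X.$$
Let $g$ be a germ at $y$ which is not a zero-divisor on $f(X)$. Its pullback vanishes on no nonempty open subset of $X$ near $X_y$. We have $F_{-n}\psi_{g,1}M=0$, because $F$ is shifted by 1 in the definition of $\psi_g$ for right modules. As $\can$ is strictly surjective, we get $F_{-n}\varphi_{g,1}M=0$. Hence $F_{-n}\varphi_{g,1}\Hc^if_*M=0$ by (1.2.1).
\sk
Let $s$ be a germ of section of $R^if_*\omega_X$ with $gs=0$. View it as a section of $F_{-n}$ of the direct image of $\Hc^if_*M$ under the graph embedding $t=g$. It is then annihilated by $t$. For the Kashiwara--Malgrange filtration $V$, the kernel of $t$ lies in $V_0$ and injects into $\Gr^V_0=\varphi_{g,1}\Hc^if_*M$, see \cite[\S3.1]{mhp}. So $s=0$. This proves torsion-freeness at $y$, and hence near $y$.
\msn
{\bf 2.6.~Proof of Theorem~2.} The results of 2.1--2.5 are now available at every point of $Y$. In particular we have strictness and the conclusions of (D) everywhere. Put $\Hc^j:=\Hc^jf_*\M$.
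\sk
(i) We verify the conditions of \cite[5.1.6]{mhp} by induction on $\dim\Supp\M$. They concern the strict support decomposition, the cycle functors along locally defined functions $g$, and the direct factors supported at points.
\sk
Given $g$, the factors of $\M$ supported in $g^{-1}(0)$ have direct images supported in $g^{-1}(0)$, and only contribute a direct factor to $\Ker\Var$. We may therefore discard them. Then $\psi_g\M$ and $\varphi_{g,1}\M$ have supports of smaller dimension. By the inductive hypothesis, (E) and (1.2.1), the objects $\psi_g\Hc^j$ and $\varphi_{g,1}\Hc^j$ belong to $\MHW(Y)$, and $\can$, $\Var$ are morphisms in this category. By Lemma~2.3b, their weight filtrations are the monodromy filtrations centered at $w+j-1$ and $w+j$, as required. The decomposition (2.4.1) holds in $\MHW(Y)$, since a bijective morphism there is an isomorphism. By \cite[Lem.\,5.1.4]{mhp} we get the strict support decomposition $\Hc^j=\bigoplus_Z\Hc^j_Z$, compatibly with $F$.
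\sk
Let $y$ be a general point of a strict support $Z$ of dimension $d$. Choose coordinates such that $Z=\{t_{d+1}=\dots=t_m=0\}$ near $y$. Take $\Theta_i=\psi_{t_i}$ for $i\les d$ and $\Theta_i=\varphi_{t_i,1}$ for $i>d$. By (D), the identification $\Phi\Hc^j=T^j\M$ respects $F$. The projector onto $\Hc^j_Z$ thus induces a real projector of $T^j\M$ which preserves $F$ and commutes with $\nu$. It also preserves $W$, which is the monodromy filtration of $\nu$ centered at $w-d+j$. Since $\nu$ vanishes on its image, we conclude that
$$\Phi\Hc^j_Z\ \text{ is a direct factor of the Hodge structure }\ \Gr^W_{w-d+j}T^j\M.\leqno(2.6.1)$$
For $d=0$ this says that $\Hc^j_{\{y\}}$ is given by a Hodge structure of weight $w+j$. This is the last condition, and (i) follows.
\sk
(ii) Choose a Whitney stratification of $Y$ with countably many connected strata for which $\RR f_*K$ is constructible, and a point $y_s$ in each stratum. For any $\ell\in H^2(X,\R)$, the supports of the kernel and cokernel of (1) are unions of strata. So (1) holds on $Y$ as soon as it holds near each $y_s$.
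\sk
By Lemma~2.2 and (2.2.1), the condition at $y_s$ is the non-vanishing of a product of finitely many determinants. This product is a polynomial in the restriction of $\ell$ to $X_{y_s}$, and it is not identically zero on $H^2(X,\R)$ by the hypothesis and Theorem~1. Since $H^2(X,\R)$ is a product of at most countably many lines, Baire's theorem gives a class $\ell$ satisfying all these conditions. We then apply Deligne's criterion on $Y$. The local strict support decompositions are unique, so they glue, and we get (2).
\sk
(iii) The map $\ell:P^j\to P^{j+2}$ preserves the strict support decomposition. In (2.6.1), $\Phi\Hc^j_Z$ is the fiber at $y$ of the generic variation of $\Hc^j_Z$. By Proposition~2.2, $\ell$ is therefore a morphism of the generic variations. The Hodge filtration of a Hodge module with strict support is determined by its generic restriction, through the formula \cite[(3.2.2.2)]{mhp}. So $\ell:\Hc^j\to\Hc^{j+2}(1)$ is a morphism of Hodge modules, and (1) is an isomorphism of Hodge modules.
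\sk
The pairing $f_*S$ is compatible with $F$ by duality for proper morphisms \cite[\S2.5]{mhp}. We check the remaining conditions for a polarization \cite[5.2.10]{mhp} by induction on $\dim\Supp\M$. Let $g$ be as in (i), with no strict support of $\M$ contained in $g^{-1}(0)$. By the inductive hypothesis, the $E_1$-terms of the weight spectral sequences for $f_*\psi_g\M$ and $f_*\varphi_{g,1}\M$ are polarized by $(N_g,\ell)$. By Lemma~1.1a\,(iii), so are
$$\Gr^W\psi_g\Hc^{\bullet}\q\text{and}\q\Gr^W\varphi_{g,1}\Hc^{\bullet}.$$
The first of these gives the condition for the strict supports of positive dimension.
\sk
It remains to treat a strict support $\{y\}$. For the factors of $\M$ supported in $X_y$ we use Theorem~1.5. For the other factors we can choose $g$ as above with $g(y)=0$. Then $\Hc^{\bullet}_{\{y\}}$ is an orthogonal direct factor of $\varphi_{g,1}\Hc^{\bullet}$ on which $N_g$ vanishes, so it is polarized by $\ell$. This completes the proof of Theorem~2.
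\msn
{\bf 2.7.~Examples.} Let $C\to\Delta$ be the smooth toric surface over the unit disk whose fiber over $t\ne0$ is $\C^*$, and whose central fiber is an infinite chain of projective lines. The Tate curve ${\mathcal E}:=C/t^{\Z}$ is proper over $\Delta$. It has a fiberwise $\C^*$-action, and its central fiber is a nodal cubic.
\msn
{\bf Example~2.7a.} Let $X$ be the quotient of $C\times C\times\Delta$, lying over $\Delta^3$ with coordinates $(t_1,t_2,s)$, by the two transformations
$$(z_1,z_2)\mapsto(t_1z_1,e^sz_2),\q(z_1,z_2)\mapsto(z_1,t_2z_2).$$
This is a manifold proper over $\Delta^3$. Its central fiber is a product of two nodal cubics, so Theorem~1 applies. A smooth fiber is a torus whose lattice has a basis $a_1,a_2,b_1,b_2$ with $b_1=\tau_1a_1+\tau_3a_2$ and $b_2=\tau_2a_2$ in $\C^2$, where $2\pi i(\tau_1,\tau_2,\tau_3)=(\log t_1,\log t_2,s)$. A flat class which has type $(1,1)$ on all nearby fibers is an alternating form $\alpha$ on the lattice such that
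$$\alpha(b_1-\tau_1a_1-\tau_3a_2,\ b_2-\tau_2a_2)=0$$
identically in $\tau$. The coefficient of $\tau_3$ gives $\alpha(a_2,b_2)=0$. Thus $\alpha$ has degree zero on the elliptic curve $\{z_1=1\}$, and no neighborhood of the central fiber is K\"ahler.
\sk
For a global example, the twistor family of a K3 surface satisfies the hypothesis of Theorem~2\,(ii). Its second direct image is a non-constant variation of Hodge structure on $\PP^1$, and so is not polarizable.
\msn
{\bf Example~2.7b.} Let $X:=(\C^2\setminus\{0\})\times_{\C^*}{\mathcal E}\to\Delta$. This is a degeneration of Hopf surfaces with smooth total space, of a type first considered by Kodaira. The fiber $X_0$ is obtained from the Hirzebruch surface ${\mathbb F}_1$ by identifying two disjoint sections, so it is of class $\Cc$. The two sections are not homologous, and the Mayer--Vietoris sequence gives $H^3(X_0,\R)=0$. For $t\ne0$ the group $H^1(X_t,\R)=\R$ comes from $X$, so the dual group $H^3(X_t,\R)=\R$ has trivial monodromy. Hence the local invariant cycle theorem fails, and with it (2). The hypothesis of Theorem~1 thus cannot be weakened to that of Theorem~3.
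\msn
{\bf Example~2.7c.} The elliptic fibration of a Hopf surface over $\PP^1$ has projective fibers, and its Leray spectral sequence does not degenerate at $E_2$. So the additional hypothesis in Theorem~2\,(ii) cannot be dropped. The hypothesis of Theorem~3 cannot be dropped either. Strictness fails for the Iwasawa manifold. Moreover Nakamura \cite{Na} constructed smooth families of threefolds in which $h^{3,0}$ jumps, and for such a family over a disk some $R^if_*\omega_X$ has torsion.

\end{document}
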